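\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newcommand{\br}{\mathbb R}
\newcommand{\bz}{\mathbb Z}
\newcommand{\bq}{\mathbb Q}
\newcommand{\ft}{\mathbb F_2}
\newcommand{\bs}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\w}{\wedge}
\newcommand{\ot}{\otimes}
\newcommand{\Si}{\Sigma}
\newcommand{\si}{\sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{re}
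\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Embeddings of closed manifolds]{Asymptotically optimal embeddings of closed manifolds in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Statement of results}\label{intro}
Write $\alpha(n)$ for the sum of the binary digits of $n$, and $E(n)$ for the least $m$ such that every closed smooth $n$-manifold embeds smoothly in $\br^m$. The Stiefel--Whitney classes of a product of real projective spaces show that $E(n)\ge 2n-\alpha(n)+1$. The embedding conjecture asserts that equality holds (see \cite[\S2]{Sk}). We prove that, in almost all dimensions, the conjectured saving over Whitney's bound $2n$ is asymptotically correct.

\begin{thm}\label{main1}
For every $\epsilon>0$, the integers $n$ with $E(n)\le 2n-(1-\epsilon)\alpha(n)$ have density $1$. Consequently, as $n\to\infty$ in a set of density $1$,
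$$E(n)=2n-(1+o(1))\alpha(n)=2n-(\tfrac12+o(1))\log_2n.$$
\end{thm}

This follows from a statement about individual dimensions. Let $g(e)$ be the least $L\ge0$ such that, for every $2$-local connective spectrum $X$, all elements of $\pi_eX$ of Adams--Novikov filtration greater than $L$ are zero. Then $g(e)\le e$ for connectivity reasons. The nilpotence theorem (\cite{DHS}), in a form due to Hopkins and Smith, says that $g(e)=o(e)$; see \cite[3.28 and 3.30]{Mat}.

\begin{thm}\label{main2}
Let $d\ge0$ and $n>8d+20$. Suppose that
$$\alpha(m)>d+2+2g(d+2)\quad\text{whenever}\quad |m-n|\le 8d+20.$$
Then every closed smooth $n$-manifold embeds smoothly in $\br^{2n-d}$.
\end{thm}

The published results for arbitrary manifolds, collected in \cite[\S2]{Sk}, save at most two dimensions. Whitney (\cite{Wh}) proved $E(n)\le 2n$, and $E(n)\le 2n-1$ if $n$ is not a power of 2 (\cite{HH}, \cite{Mas}). Embeddings in $\br^{2n-2}$ were obtained under further hypotheses by Bausum (\cite{Ba}) and Thomas (\cite{Th}). Brown (\cite{Br}) proved the conjecture up to cobordism, and Cohen (\cite{Co}) proved its analogue for immersions. Neither of these two theorems is used here. For projective spaces themselves, large savings go back to Mahowald and Milgram (\cite{MM}). We do not obtain the exact conjecture. Nor does Theorem \ref{main2} give anything when $n$ lies just below an integer with few nonzero digits, for example when $n=2^j-1$.

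The problem is one of obstruction theory. In the work of Davis and Zelov on projective spaces (\cite{DZ}), which was our starting point, the $k$-invariants of a tower and their indeterminacies are examined one at a time. That is out of reach when $d$ is large. We regard the entire obstruction as a natural transformation, and show that every natural transformation of its type is null. The result is a stable cohomotopy version of Massey's theorem (\cite{Mas}) on dual Stiefel--Whitney classes, of the kind asked for in \cite{Me}.

As in Massey's theorem, $\alpha$ appears because a Steenrod operation on a class of degree $j$ can be nonzero only in a degree $m$ with $\alpha(m)\le j$. The difficulty is that a tower twisted by the normal bundle involves cochains of degree considerably larger than $d$. We therefore measure cochains by a weight in place of their degree. The weight is defined using complex cobordism, through the functor of \cite{GIKR} (see also \cite{Ps}), and it imitates the weight in motivic cohomology. Wilson's splitting theorem shows that a tower with torsion-free layers causes no loss of weight, and the nilpotence theorem reduces us to such towers.

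\section{Proof of embeddings}\label{emb}
In this section, we deduce Theorems \ref{main1} and \ref{main2} from a vanishing theorem. We work with $\infty$-categories. A spectrum is $c$-connective if its homotopy groups vanish below degree $c$. A $C_2$-spectrum means a spectrum with $C_2$-action, and $\si$ is the sign representation.

\begin{prop}[\cite{Ha}, \cite{Cr}]\label{haef}
Let $M$ be a closed smooth $n$-manifold, and let $2m\ge3(n+1)$ and $m\ge n+2$. Let $M^*=M\times M-\Delta$, with the involution that exchanges the factors. If the Euler class
$$\gamma:M^*_+\to S^0\to S^{m\si}$$
is zero as an equivariant stable map, then $M$ embeds smoothly in $\br^m$.
\end{prop}
Indeed, in this range the vanishing of $\gamma$ gives an equivariant map $M^*\to S^{m-1}$, and Haefliger's theorem then gives the embedding. Since $\gamma$ is nonequivariantly zero, it vanishes after 2 is inverted. So \emph{from now on all spectra and abelian groups are localized at $2$}, and $\bz$ means $\bz_{(2)}$.

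A \emph{triple} consists of a spectrum $A$, a $C_2$-spectrum $U$, and a map $A\to U^{tC_2}$ to the Tate construction. We denote it by $(A,U)$. Triples form a stable $\infty$-category. For $k\ge0$, put $U_k=(S^{k\si}\w U)_{hC_2}$. The norm cofibration gives a natural map
$$\delta_k:A\to U^{tC_2}\simeq(S^{k\si}\w U)^{tC_2}\to\Si U_k.$$

A \emph{pair} $(B,Z)$ is a finite complex $B$ with a local system of spectra $Z$. A map $(B,Z)\to(B',Z')$ is a map $f:B\to B'$ together with a map $Z\to f^*Z'$. Write $(B;Z)$ for the colimit of $Z$ over $B$; if $Z=S^V$ for a virtual bundle $V$, this is the Thom spectrum. The Tate diagonal $Z\to(Z\w Z)^{tC_2}$ (\cite[III.1]{NS}), applied in each fiber, defines a functor from pairs to triples,
$$T(B,Z)=\bigl((B;Z),\,(B;Z\w Z)\bigr).$$
Call a pair \emph{admissible} if either $Z=S^V$ with $V$ oriented of virtual dimension 0, or $B$ is a point and $Z$ is connective of finite type. The remaining sections are devoted to the following result.

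\begin{thm}\label{van}
Let $e\ge0$, $r>6e+2$, and $k=r-e$. Suppose that $\alpha(m)>e+2g(e)$ for $r-6e-2\le m\le r+8e+1$. Apply $T$ to a commutative square of admissible pairs, and let $(A,U)$ be the total cofiber. Then $\delta_k:\pi_{r+1}A\to\pi_rU_k$ is zero.
\end{thm}

The relation between $\gamma$ and $\delta_k$ used below is a form of the relation between double points and the Hopf invariant; compare \cite{CR}.

\begin{proof}[Proof of Theorem \ref{main2}]
Put $r=n+1$, $e=d+2$, and $k=r-e$. Then $r+k=2n-d$, and the numerical hypotheses of Theorem \ref{van} and Proposition \ref{haef} hold. Let $Z=S^{r-TM}$ and $X=(M;Z)$. Atiyah duality identifies $X$ with $F(M_+,S^r)$. Let $z:S^r\to X$ be the map induced by $M\to *$.

Let $Q$ be the cofiber of the diagonal map $(M;Z\w Z)\to X\w X$. By equivariant Atiyah duality, that map is dual to the collapse of $M\times M$ onto a tubular neighborhood of $\Delta$. Hence $Q\simeq F(M^*_+,S^{r+r\si})$, and $\gamma$ is the image under $z\w z$ of the inclusion of fixed points
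$$\iota\in\pi_r(S^{k\si}\w S^r\w S^r)^{hC_2}$$
in the group $\pi_r(S^{k\si}\w Q)^{hC_2}$.

Let $\lambda$ be the orientation line bundle of $M$, let $\widetilde M$ be its sphere bundle, and let $Z_0=S^{r-TM-\lambda}$. The pairs $(M,Z_0)$ and $(\widetilde M,Z_0)$ are admissible. Put $X_0=(M;Z_0)$ and $X_1=(\widetilde M;Z_0)$. Since $Z=Z_0\w S^\lambda$, we have $X=X_0/X_1$. Let $\overline X$ be the cofiber of $\tau_{\le e}X_1\to\tau_{\le e}X_0$. The map $X\to\overline X$ has $(e+1)$-connective fiber, and it kills $z$ because $\pi_r\overline X=0$. Consider the square
$$\begin{CD}
(\widetilde M,Z_0)@>>>(M,Z_0)\\
@VVV @VVV\\
(*,\tau_{\le e}X_1)@>>>(*,\tau_{\le e}X_0).
\end{CD}$$
Its right column maps to $(M,Z)\to(*,\overline X)$, and on the left column this map factors through $(\widetilde M,0)\to(*,0)$. Thus its total cofiber maps to the triple
$$T(*,\overline X)/T(M,Z)=(\overline X/X,\overline Q),$$
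by an equivalence on first components. By Theorem \ref{van}, $\delta_k$ is zero on $\pi_{r+1}(\overline X/X)$.

Now $T(*,X)/T(M,Z)=(0,Q)$. The cofiber of the map $T(*,S^r)\to(0,Q)$ given by $z$ is a triple $(S^{r+1},U)$ with $U=Q/(S^r\w S^r)$. A nullhomotopy of $z$ in $\overline X$ gives a map from this triple to $(\overline X/X,\overline Q)$. The fiber of $U\to\overline Q$ is $(e+1)$-connective, so $\pi_rU_k\to\pi_r\overline Q_k$ is injective. Therefore $\delta_k$ vanishes on the generator of $\pi_{r+1}S^{r+1}$, and the Tate class of this generator lifts to some $y\in\pi_{r+1}(S^{k\si}\w U)^{hC_2}$.

The boundary of $y$ lies in $\pi_r(S^{k\si}\w S^r\w S^r)^{hC_2}$ and has, up to sign, the same image as $\iota$ in the Tate construction. Since the corresponding homotopy orbits are $(2r+k)$-connective, this boundary is $\pm\iota$. By exactness $\gamma=0$, and Proposition \ref{haef} applies.
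\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume $\epsilon<1$. Consider $n$ with $2^{j-1}\le n<2^j$, and let $c=\lceil2\log_2j\rceil$. Outside a proportion of these $n$ which tends to 0, the distance from $n$ to every multiple of $2^c$ exceeds $9j$, and $|\alpha(n)-j/2|\le j^{2/3}$. For such $n$, every $m$ with $|m-n|\le9j$ has the same digits as $n$ apart from the last $c$, so $\alpha(m)\ge\alpha(n)-c$. Since $g(e)=o(e)$, Theorem \ref{main2} applies with $d=\lceil(1-\epsilon)\alpha(n)\rceil$ when $j$ is large. The second assertion follows from the lower bound on $E(n)$, on letting $\epsilon$ tend to 0 slowly.
\end{proof}

\section{Weights of cochains}\label{wts}
In this section, we filter the cochains of a finite complex, and we show that certain local systems can be filtered compatibly.

A filtered spectrum $E$ is a sequence $\cdots\to E^{v+1}\to E^v\to\cdots$ of \emph{levels}, indexed by the integers. Its colimit is $|E|$, and its shift $E(w)$ has $E(w)^v=E^{v-w}$. Filtered spectra are tensored by Day convolution. For a spectrum $X$, let $\tau X$ have levels $\tau_{\ge v}X$, and let $X(w)$ be $X$ in levels $v\le w$ and 0 in the others. Put $\bs=\tau S$. This is a commutative ring, and $H\bz(0)=\tau H\bz$ is an $\bs$-algebra.

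Following \cite{GIKR}, define a lax symmetric monoidal functor $\Gamma$ by
$$(\Gamma X)^v=\Tot\,\tau_{\ge2v}(MU^{\w(\bullet+1)}\w X).$$
The normalized term of $MU^{\w(\bullet+1)}$ in degree $s$ is $2s$-connective. Hence $(\Gamma S)^v$ is $v$-connective, and it is $S$ for $v\le0$. So there is a map of commutative rings $\Gamma S\to\bs$.

\begin{lem}\label{finite}
If $X$ is a finite spectrum, then $\Gamma X$ is a finite $\Gamma S$-module, $|\Gamma X|\simeq X$, and
$\Gamma X\ot_{\Gamma S}\tau_{\ge2\star}MU\simeq\tau_{\ge2\star}(MU\w X)$.
\end{lem}
\begin{proof}
Suppose that in a cofibration $X'\to P\to X$ the map $MU_*P\to MU_*X$ is onto in even degrees. Then $\Gamma$ and $\tau_{\ge2\star}(MU\w-)$ both preserve this cofibration. Since $\Gamma S^{2i}=\Si^{2i}\Gamma S(i)$, the lemma follows for complexes with even cells.

For any finite $X$ there is such a cofibration in which $P$ is a finite sum of even suspensions of duals of skeleta of $MU$. Then $MU_*X'$ is even, and repeating the construction produces its successive syzygies. The $MU$-homology of a finite spectrum is finitely presented of finite projective dimension (\cite{CS}). We thus reach a spectrum with free even $MU$-homology, which is a complex with even cells.
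\end{proof}

For a finite complex $B$, define the commutative $\bs$-algebra
$$R=R_B=\Gamma F(B_+,S)\ot_{\Gamma S}\bs.$$
It is a finite $\bs$-module, and $|R|=F(B_+,S)$. We abbreviate $R\ot_{\bs}E$ to $R\ot E$. This functor of $E$ commutes with limits and colimits. Put
$$\cC_w(B)=(R\ot H\bz(w))^0,\qquad \cH_w(B)=\cC_w(B)/\cC_{w-1}(B).$$
The $\cC_w$ form an increasing filtration of the cochains $F(B_+,H\bz)$. Choose polynomial generators $a_i\in\pi_{2i}MU$. Then $H\bz(0)$ is the quotient of $\tau_{\ge2\star}MU$ by the $a_i$. By Lemma \ref{finite}, $\cC_w(B)$ is naturally the colimit over $h$ of the total cofibers of the Koszul cubes
\begin{equation}\label{cube}
I\mapsto\tau_{\ge-2w}F(B_+,\Si^{|a_I|}MU),\qquad I\subset\{1,\dots,h\},\quad |a_I|=\textstyle\sum_{i\in I}2i.
\end{equation}
In particular, $\cC_w$ is $(-2w)$-connective.

The next lemma takes the place of the Beilinson--Lichtenbaum theorem of motivic cohomology. The bound on $\Tor$ in its proof is akin to the unstable Landweber filtration of \cite{BJW}, and to the syzygy theorem for algebraic cobordism in \cite{Se}. Tensor products with abelian groups are derived.

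\begin{lem}\label{wilson}
We have $\cC_w=0$ for $w<0$, and $\cC_0(B)=H^0(B;\bz)$. For every abelian group $\pi$, the homotopy of $\cH_w\ot\pi$ lies in degrees $[-2w,-w]$. If $\pi$ is free and $w\ge2$, it lies in degrees $[-2w,-w-1]$.
\end{lem}
\begin{proof}
By (\ref{cube}), $\cH_w$ is an extension of the two complexes $\Si^{-l}K^l$, for $l=2w$ and $l=2w-1$, where $H_sK^l$ is the part of
$$\Tor_s^{MU_*}(MU^*B,\bz)=\Tor_s^{BP_*}(BP^*B,\bz)$$
in cohomological degree $l$. Let $K_h^l$ be the Koszul complex of $BP\la h\ra^*B$ on $v_1,\dots,v_h$, with terms $BP\la h\ra^{l+|v_I|}B$. Since $B$ is finite, it computes this $\Tor$ for large $h$.

By Wilson's splitting theorem (\cite{Wi}), $BP\la h\ra^jB\to BP\la h-1\ra^jB$ is onto for $j\le2^{h+1}-2$. Hence
$$v_h:BP\la h\ra^{j+|v_h|}B\to BP\la h\ra^jB$$
is injective for $j\le2^{h+1}-1$, and has cokernel $BP\la h-1\ra^jB$ for $j\le2^{h+1}-2$. If $I\subset\{1,\dots,h-1\}$, then $|v_I|\le2^{h+1}-2h-2$. So, for $h\ge1$, we have $K_h^l\simeq K_{h-1}^l$ when $l\le2h$. When $l=2h+1$, injectivity still shows that $H_sK_h^l=0$ for $s\ge h$.

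It follows that $K^l\simeq H^l(B;\bz)$ for $l\le2$, and that $H_sK^l=0$ for $s\ge\lfloor l/2\rfloor$ when $l\ge2$. Thus $\cH_w=0$ for $w<0$, and the connectivity of $\cC_w$ gives the first sentence. For $w\ge2$, the homotopy of $\cH_w$ lies in $[-2w,-w-1]$, and tensoring with $\pi$ adds at most one degree. For $w=0$ or 1, it lies in $[-2w,-w]$, and the top group $H^w(B;\bz)$ is free.
\end{proof}

Give $R$-modules the $t$-structure whose connective part is generated under colimits and extensions by the modules $\Si^vR(v)$. We write $N\ge c$ and $N\le c$ for the resulting conditions. Thus $N\le c$ means that $\pi_iN^v=0$ for $i>v+c$. Lower bounds add under $\ot_R$ and are preserved by change of $B$. If $N\ge c$ and $N'\le c'$, then the spectrum $\map_R(N,N')$ has homotopy in degrees at most $c'-c$. When $B$ is a point, $R=\bs$, truncations are formed levelwise, and the heart consists of the graded $\pi_*S$-modules.

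\begin{lem}\label{layers}
Let $E$ be an $\bs$-module with $E^v=0$ for $v>w$. The Whitehead tower of $E$ gives $(R\ot E)^u$ a complete and exhaustive filtration, natural in $B$. Its quotients are finite extensions of the spectra
$$\Si^a\cH_{v-u}\ot\pi_aE^v,\qquad u\le v\le w,$$
with each $(a,v)$ occurring once. In particular, if $E\le c$, then $R\ot E\le c$.
\end{lem}
\begin{proof}
Filter an object of the heart by its submodules of elements of degree at least $v$. This expresses it as a union of finite extensions of objects concentrated in a single level. Up to suspension, such an object is the cofiber of $H\pi(v-1)\to H\pi(v)$. It contributes $\cH_{v-u}\ot\pi$, which is zero if $v<u$. The last assertion follows from Lemma \ref{wilson}.
\end{proof}

An $R$-module $N$ has a \emph{realization} $\re N$, the local system whose fiber at $b$ is the base change of $|N|$ along evaluation $F(B_+,S)\to S$ at $b$. This functor is exact, symmetric monoidal, and compatible with pullback. It sends $R\ot E$ to the constant system $|E|$. Its right adjoint sends a local system to its spectrum of sections, placed in all levels.

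Let $Y$ have finitely many nonzero homotopy groups. We claim that
\begin{equation}\label{unit}
\text{the cofiber of the unit map of } R\ot(\tau Y)(c)\text{ is }\le-c-1.
\end{equation}
Indeed, this cofiber is the colimit over $c'\to\infty$ of $R\ot\bigl((\tau Y)(c')/(\tau Y)(c)\bigr)$, and Lemma \ref{layers} applies to each term.

Call an $R$-module \emph{standard} if it is a finite extension of \emph{layers} $R\ot\Si^jH\pi(j)$, with $j\ge0$ and $\pi$ finitely generated. Standard modules are $\ge0$.

\begin{prop}\label{lift}
Realization is fully faithful on standard modules. Let $Z$ be a local system whose homotopy groups are finitely generated, constant, and concentrated in degrees $[0,t]$. If these groups are free, or if $B$ is a point, then $Z$ is the realization of a standard module whose layers have $j\le t$.
\end{prop}
\begin{proof}
By (\ref{unit}), the unit map of a standard module has cofiber $\le-1$. This proves the first assertion. If $B$ is a point, we use $\tau Z$.

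In the other case, suppose inductively that $\tau_{<j}Z=\re N$, where the layers of $N$ have free coefficient groups and degrees less than $j$. Let $\pi=\pi_jZ$. It suffices to lift the $k$-invariant $\tau_{<j}Z\to\Si^{j+1}H\pi$ to a map
$$N\to R\ot\Si^{j+1}H\pi(j),$$
for the fiber of such a map is standard. The obstruction is a map from $N$ to the cofiber $C$ of the unit map of the target. The level $C^v$ is built from the spectra $\Si^{j+1}\cH_w\ot\pi$ with $w>j-v$. By Lemma \ref{wilson}, $C\le0$. Moreover $\pi_vC^v=0$ for $v<j$, because then $w\ge2$ and $\pi$ is free.

The cofiber of $\bs\to H\bz(0)$ is $\ge1$. Hence, for $v<j$, the group $[R\ot\Si^vH\bz(v),C]$ injects into $\pi_vC^v=0$. Therefore $[N,C]=0$.
\end{proof}

\section{Operations on cochains of bounded weight}\label{ops}
In this section, a presheaf is a contravariant functor from finite complexes to spectra. Abelian groups are regarded as Eilenberg--Mac\,Lane spectra. Let $\cP_w$ be the smallest class of presheaves which is closed under colimits and desuspension and contains the objectwise smash products
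$$\cC_{w_1}\w\cdots\w\cC_{w_q},\qquad q\ge1,\quad w_1+\cdots+w_q\le w.$$
Then $\cP_w\w\cP_{w'}\subset\cP_{w+w'}$, and $\cH_w\ot\pi\in\cP_w$ for every abelian group $\pi$.

\begin{thm}\label{noops}
Suppose that $\alpha(m)>w\ge0$, and that $P\in\cP_w$ has torsion homotopy groups. Then the spectrum of natural transformations from $P$ to the presheaf $H^m(-;\bq/\bz)$ is zero.
\end{thm}

We use the following results of Wilson (\cite{Wi}) and Ravenel and Wilson (\cite[3.14 and \S4]{RW}). For $p>0$, the space $\Omega^\infty\Si^{2p}MU$ has torsion-free homology, and its mod 2 homology is a polynomial algebra. Let $Q_{p,m}$ be the indecomposables of this algebra in degree $m$; we call $(p,m)$ the bidegree. Allowing all integers $p$, with identity components when $p\le0$, we obtain a module over $\ft[a_1,a_2,\dots]$, where $a_i$ has bidegree $(-i,0)$. For the filtration by powers of the ideal $(a_1,a_2,\dots)$, the associated graded module agrees for $m>0$ with
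$$\ft[a_1,a_2,\dots,b_0,b_1,\dots]/(\rho_1,\rho_2,\dots),\qquad \rho_j=\sum_{i=1}^jv_ib_{j-i}^{2^i}.$$
Here $b_j$ and $\rho_j$ both have bidegree $(1,2^{j+1})$, and the $\rho_j$ form a regular sequence.

Consequently the Koszul homology of $Q_{*,*}$ with respect to the $a_i$ is bounded above by $\ft[b_0,b_1,\dots]\ot\Lambda(\rho_1,\rho_2,\dots)$. A monomial of bidegree $(w,m)$ in this algebra expresses $m$ as a sum of $w$ powers of 2. Thus
\begin{equation}\label{kos}
\text{the Koszul complex of $Q_{*,*}$ is acyclic in bidegree $(w,m)$ if $\alpha(m)>w$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{noops}]
For a covariant functor $\Phi$ on finite complexes, let $\la P,\Phi\ra$ denote the coend. It preserves colimits in $P$. The spectrum in the theorem is the Brown--Comenetz dual of $\la P,H_m(-;\bz)\ra$. Since $P$ is torsion, it suffices to prove that this coend vanishes mod 2.

For any space $K$, the finite complexes over $K$ form a filtered category. So, with any coefficients,
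$$\la\Si^\infty_+\Map(-,K),H_m\ra=H_mK.$$
For a functor $\Psi$ from finite pointed sets to spectra, form the stabilization
$$\partial\Psi=\colim_q\Si^{-q}|\Psi(S^q_\bullet)/\Psi(*)|,\qquad S^q_\bullet=(\Delta^1/\partial\Delta^1)^{\w q}.$$
A connective spectrum $X$ is $\colim_q\Si^{-q}\Si^\infty\Omega^\infty\Si^qX$. Hence, naturally in $B$ and in the spectrum $E$,
\begin{equation}\label{stab}
\tau_{\ge0}F(B_+,E)\simeq\partial\bigl(J\mapsto\Si^\infty_+\Map(B,\Omega^\infty(J\w E))\bigr).
\end{equation}

We apply this to the vertices of (\ref{cube}) when $w>0$, and to $\cC_0=\tau_{\ge0}F(B_+,H\bz)$. It shows that the generators of $\cP_w$ are built from presheaves represented by spaces with torsion-free homology. So, for $P\in\cP_w$, the reduction of $\la P,H_m(-;\bz)\ra$ mod 2 is $\la P,H_m(-;\ft)\ra$. For the rest of the proof, homology has coefficients in $\ft$. The K\"unneth formula extends from representable presheaves to
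$$\la P\w P',H_m\ra\simeq\bigoplus_{i+j=m}\la P,H_i\ra\ot_{\ft}\la P',H_j\ra.$$
Since $\alpha$ is subadditive, we need only show that $\la\cC_w,H_m\ra=0$ when $\alpha(m)>w$. This is clear for $w=0$, where the representing spaces are discrete.

Let $w>0$. Up to a common suspension, the vertex $I$ of (\ref{cube}) contributes
$$\partial\bigl(J\mapsto H_m\Omega^\infty(J\w\Si^{2p}MU)\bigr),\qquad 2p=2w+|a_I|.$$
Filter the homology algebra by powers of its augmentation ideal. This filtration is finite in each degree and natural in $I$ and $J$. Its associated graded algebra is
$$\bigotimes_{m'>0}\Sym(Q_{p,m'}\ot\widetilde\ft[J]).$$

If $\Psi$ and $\Psi'$ are reduced functors to vector spaces, then $|(\Psi\ot\Psi')(S^q_\bullet)|$ is $2q$-connective by the Eilenberg--Zilber theorem, so $\partial(\Psi\ot\Psi')=0$. This is a form of Pirashvili's vanishing lemma (\cite{Pi}). If $l$ is not a power of 2, some $\binom li$ with $0<i<l$ is odd, and then $\Sym^l$ is a retract of $\Sym^i\ot\Sym^{l-i}$. Thus the only terms left are $\Theta_l(Q_{p,m'})$, where $m=lm'$, $l$ is a power of 2, and
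$$\Theta_l(V)=\partial\bigl(J\mapsto\Sym^l(V\ot\widetilde\ft[J])\bigr).$$
By the same vanishing lemma, $\Theta_l$ is additive. It therefore extends to a colimit-preserving functor on the derived category of $\ft$. So the colimit of the total cofibers of these terms is the value of $\Theta_l$ on the Koszul complex of $Q_{*,*}$ in bidegree $(w,m')$. Since $\alpha(m')=\alpha(m)>w$, this is zero by (\ref{kos}).
\end{proof}

\section{Proof of the vanishing theorem}\label{pfvan}
In this section, we prove Theorem \ref{van}. Put
$$L=g(e),\qquad t=e+L,\qquad W=e+2L,\qquad b=2t+L.$$
We first replace the given square by one that has weights. For a local system $Z$, let
$$Z'=\Tot_L\,\tau_{\le t}(MU^{\w(\bullet+1)}\w Z),$$
formed fiberwise. Let $(A',U')$ be the total cofiber obtained by making this replacement at each vertex. It receives a map from $(A,U)$.

\begin{lem}\label{inj}
The map $\pi_rU_k\to\pi_rU'_k$ is injective.
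\end{lem}
\begin{proof}
Put $DZ=(S^{k\si}\w Z\w Z)_{hC_2}$, so that $U_k$ is the total cofiber of the spectra $(B;DZ)$. For connective $X$, the map $DX\to D\tau_{\le t}X$ is an equivalence after applying $\tau_{\le k+t}$. For a commutative ring $E$, multiplication gives a map $D(E\w Z)\to E\w DZ$. Together these give a natural map
$$DZ'\to\Tot_L\,\tau_{\le k+t}(MU^{\w(\bullet+1)}\w DZ)$$
under $DZ$. Take colimits over $B$ and total cofibers. The resulting target receives a map from $\Tot_L(MU^{\w(\bullet+1)}\w U_k)$ whose fiber is $(k+t+1-L)$-connective, that is, $(r+1)$-connective. So an element of the kernel has Adams--Novikov filtration greater than $L$. Since $U_k$ is $k$-connective and $r=k+e$, that element is zero.
\end{proof}

It remains to show that $\delta_k$ vanishes on $\pi_{r+1}A'$. For an admissible pair, each $\tau_{\le t}(MU^{\w(q+1)}\w Z)$ satisfies the hypotheses of Proposition \ref{lift}; orientability makes its homotopy groups constant. Pullback preserves standard modules. By full faithfulness, the whole cosimplicial square therefore lifts to standard modules. Applying $\Tot_L$, we obtain a square of objects $(B,N)$, with $N$ an $R_B$-module and $\re N=Z'$.

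Let $G_j=R\ot\Si^{3j}H\bz(j)$ for $0\le j\le t$, and let $\cD(B)$ be the stable subcategory of $R_B$-modules that they generate. The finite limit $\Tot_L$ desuspends at most $L$ times, and $H\pi$ is the cofiber of a map of finite free $H\bz$-modules. So at each vertex of our square
\begin{equation}\label{range}
N\ge-L,\text{ and $N$ is a finite extension of modules $\Si^aG_j$ with $-b\le a\le1$.}
\end{equation}

\begin{lem}\label{homs}
The presheaf $\cA(i,j)=\map_R(G_i,G_j)$ is zero for $j<i$. For $j\ge i$, it is connective and lies in $\cP_{j-i}$.
\end{lem}
\begin{proof}
Put $w=j-i$. Since $R$ is a finite $\bs$-module, $\cA(i,j)=(R\ot E)^0$, where
$$E^v=\Si^{3w}\map_{\bs}(H\bz(0),H\bz(w-v)).$$
This is zero for $v>w$. Otherwise it is $\Si^{3w}$ of the $H\bz$-linear dual of $P^0/P^{w-v+1}$, where $P=H\bz(0)\ot_{\bs}H\bz(0)$. We have $P^0/P^1=H\bz$. For $u>0$, the normalized bar construction builds $P^u/P^{u+1}$ from the complexes
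$$\Si^{u+q}\,\pi_{u_1}S\ot\cdots\ot\pi_{u_q}S,\qquad u_1+\cdots+u_q=u,\quad u_1,\dots,u_q\ge1.$$
These have finitely many $H\bz$-cells, in degrees between 0 and $3u$. So, for $0\le v\le w$, the homotopy of $E^v$ lies in degrees $[3v,3w]$. Now apply Lemmas \ref{layers} and \ref{wilson}.
\end{proof}

Let $\chi:\pi_rU'_k\to\bq/\bz$ be any homomorphism. We will show that $\chi\delta_k=0$. Put $Y_0=\tau_{\le r}U'_k$, with trivial action, and regard $\chi$ as a map $Y_0\to\Si^rI$, where $I$ is the Brown--Comenetz dual of $S$. The $C_2$-spectrum $Y=S^{-k\si}\w Y_0$ has homotopy in degrees $[-2L,e]$. Hence $\widetilde Y=(\tau Y)(2L)$ vanishes above level $W$. For $N\in\cD(B)$, define
\begin{align*}
\Phi(N)&=F\bigl((B;\re N\w\re N),Y\bigr)^{hC_2}=F\bigl((B;D\re N),Y_0\bigr),\\
\widetilde\Phi(N)&=\map_R(N\ot_RN,R\ot\widetilde Y)^{hC_2},\\
\Lambda(N)&=\map_R(N\ot_RN,R\ot\widetilde Y)^{tC_2},\\
\cF(N)&=F\bigl((B;\re N),\Si^{r+1}I\bigr).
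\end{align*}
These are contravariant in $(B,N)$. The last two are exact in $N$; for $\Lambda$ this holds because the Tate construction kills induced objects (\cite[III.1]{NS}). There is a natural commutative diagram
\begin{equation}\label{diag}
\begin{CD}
\widetilde\Phi@>>>\Lambda\\
@VVV @VV\theta V\\
\Phi@>>>\cF.
\end{CD}
\end{equation}
The left map is realization, and the bottom map is composition with $\delta_k$ and $\chi$. The map $\theta$ is given by realization, the lax monoidal structure of the Tate construction, the Tate diagonal, and the composite
$$Y^{tC_2}\simeq Y_0^{tC_2}\to\Si(Y_0)_{hC_2}\to\Si Y_0\to\Si^{r+1}I.$$

We now regard $\cA$ as a presheaf of spectral categories with objects $0,\dots,t$. By restriction to the $G_j$, exact contravariant functors on the categories $\cD(B)$, natural in $B$, are the same as presheaves of right $\cA$-modules. Since $\cA$ is connective, modules can be truncated. Let $\cF\to\cF'$ be the map of modules with $\cF'(G_j)=\tau_{\le3}\cF(G_j)$.

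We truncate $\Lambda$ from below, using the $t$-structure of Section \ref{wts}. Replacing $\map_R$ by the internal $\hom_R$ makes $\Lambda$ the level 0 of an exact functor with values in $R$-modules. Since $R$ is a finite $\bs$-module, the value of that functor on $G_j$ is $R\ot E_j$, where
$$E_j=\hom_{\bs}\bigl((\Si^{3j}H\bz(j))^{\ot2},\widetilde Y\bigr)^{tC_2}.$$
The module $E_j$ vanishes above level $W-2j$. Its levels have torsion homotopy groups, being Tate constructions of spectra that are bounded above. By Lemma \ref{layers}, $\tau_{\ge-b}(R\ot E_j)=R\ot\tau_{\ge-b}E_j$. These covers inherit the action of the connective $\cA$. So we obtain a map of $\cA$-modules $\Lambda'\to\Lambda$, with
$$\Lambda'(G_j)=(R\ot\tau_{\ge-b}E_j)^0.$$

\begin{lem}\label{null}
The composite $\Lambda'\to\Lambda\xrightarrow{\theta}\cF\to\cF'$ is a null map of presheaves of $\cA$-modules.
\end{lem}
\begin{proof}
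By Lemmas \ref{layers} and \ref{wilson}, the presheaf $(R\ot\tau_{\ge c}E_j)^0$ is $(c-W)$-connective for every $c$. In particular, the composite lifts to the module $\cF''$ with $\cF''(G_j)=\tau_{[-b-W,3]}\cF(G_j)$. We show that the spectrum of module maps from $\Lambda'$ to $\cF''$ is zero.

We have $\pi_i\cF(G_j)=H^{r+1-i-3j}(B;\bq/\bz)$. So $\cF''(G_j)$ is a finite extension of suspensions of presheaves $H^m(-;\bq/\bz)$ with
$$r-2-3t\le m\le r+1+b+W.$$
Since $L\le e$, all these $m$ lie in the range of Theorem \ref{van}, and so $\alpha(m)>W$.

The bar resolution of $\Lambda'$ expresses the spectrum of module maps as a totalization of products of the spectra of natural transformations
\begin{equation}\label{bar}
\map\bigl(\Lambda'(G_{j_q})\w\cA(j_{q-1},j_q)\w\cdots\w\cA(j_0,j_1),\ \cF''(G_{j_0})\bigr),
\end{equation}
where $j_0\le\cdots\le j_q$. Replace $\Lambda'(G_{j_q})$ here by its quotient $(R\ot\tau_{[-b,c]}E_{j_q})^0$. By Lemma \ref{layers}, this quotient is a torsion object of $\cP_{W-2j_q}$. By Lemma \ref{homs}, the whole source is then a torsion object of $\cP_{W-j_q-j_0}\subset\cP_W$. Theorem \ref{noops} shows that the mapping spectrum becomes zero.

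This replacement changes the source by a $(c+1-W)$-connective presheaf, while the target has no homotopy above degree 3. Letting $c$ tend to infinity, we conclude that (\ref{bar}) is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{van}]
For any of the functors $\Psi$ above, let $\Psi(\square)$ be the total fiber of its values on our square of objects $(B,N)$. Then $\Phi(\square)=F(U'_k,Y_0)$. Let $\phi\in\pi_0\Phi(\square)$ be the truncation map. Its image in
$$\pi_0\cF(\square)=\Hom(\pi_{r+1}A',\bq/\bz)$$
is $\chi\delta_k$, up to sign.

At each vertex $N\ot_RN\ge-2L$, by (\ref{range}). By (\ref{unit}), the cofiber of $\widetilde\Phi(N)\to\Phi(N)$ therefore has homotopy only in negative degrees. This property passes to total fibers, so $\phi$ lifts to $\pi_0\widetilde\Phi(\square)$. By (\ref{diag}), $\chi\delta_k$ comes from $\pi_0\Lambda(\square)$.

The cofiber of $\Lambda'(G_j)\to\Lambda(G_j)$ has homotopy in degrees at most $-b-1$. By (\ref{range}), the cofiber of $\Lambda'(\square)\to\Lambda(\square)$ has homotopy only in negative degrees. Hence $\chi\delta_k$ comes from $\pi_0\Lambda'(\square)$, and by Lemma \ref{null} it maps to zero in $\pi_0\cF'(\square)$.

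Finally, the fiber of $\cF(G_j)\to\cF'(G_j)$ is 4-connective. By (\ref{range}), the fiber at each vertex is 3-connective, and so the fiber of $\cF(\square)\to\cF'(\square)$ is 1-connective. Thus $\chi\delta_k=0$. As $\chi$ was arbitrary, $\delta_k$ vanishes on $\pi_{r+1}A'$. By Lemma \ref{inj}, it vanishes on $\pi_{r+1}A$.
\end{proof}

\end{document}
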